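# Exponential lower bounds for short generating functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming #P ⊄ FP/poly, Nguyen and Pak proved that the squares have no short generating function of polynomial length and bounded index. Under the same assumption, they proved that projections, unions, intersections and Minkowski sums can increase length superpolynomially. We remove the complexity assumption and make these bounds exponential. We also prove their conjecture that the primes have no such generating function, even when arbitrary nonzero coefficients are allowed on the primes. The proofs use, as a cited result, a theorem from a recent OpenAI preprint on the asymptotic spectrum of tensors.

## 1. Introduction

All logarithms are to base 2. We consider expressions

$$
f(t)=\sum_{i=1}^M \frac{c_i\,t^{a_i}}{\prod_{j=1}^{k_i}\bigl(1-w_{ij}t^{b_{ij}}\bigr)},\tag{1}
$$

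where $a_i,b_{ij}\in\mathbb Z$, $b_{ij}\ne0$, $c_i\in\mathbb C$ and $w_{ij}\in\mathbb C^\times$. For $k\ge1$, the expression has *index at most $k$* if all $k_i\le k$. Let $B$ be the maximum of $1$ and the $|b_{ij}|$. The *size* of (1) is $M+\log B$. We write $F(n)$ for the coefficient of $t^n$ in the Laurent expansion of $f$ at $0$.

The short generating functions (GFs) of Nguyen and Pak [NP] have $w_{ij}=1$ and $c_i\in\mathbb Q$. Their *length* is the total bit length of all constants, which is at least the size. Lower bounds on size therefore apply to length.

### Previous results

Barvinok [B06] raised the problem of proving that a given finite set has no short GF of small length. Woods [W] showed that computing projections and unions of short GFs is algorithmically hard. Nguyen and Pak conjectured that

$$\vartheta_r(t)=\sum_{n\ge0,\ n^2\le 2^r}t^{n^2}$$

has no representation of bounded index and length $\mathrm{poly}(r)$ [NP, Conjecture 1.1]. Assuming #P ⊄ FP/poly, they proved this conjecture and showed that the four operations above do not preserve polynomial length [NP, Theorems 1.2–1.5]. They made the same conjecture for the primes [NP, §9.3], and showed that its failure would give small circuits for the prime counting function. I know of no later improvement of these results.

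In a different area, a recent theorem of OpenAI [O1] has been used to prove exponential lower bounds for stabilizer rank (Liu and Zhou [LZ]) and for sums of threshold gates (Tomar [T]). Those bounds need the exact values of the target function. Ye [Y] notes that no corresponding bound is known when only the zero pattern is prescribed.

### New results

Throughout, $C$ is an absolute constant.

**Theorem 1 (squares).** *Suppose (1) has index at most $k$, and $F$ agrees with the indicator function of the squares on $[0,N]$, where $N\ge1$. Then*

$$M\cdot\bigl(k+\log (2BN)\bigr)^{Ck\log 2k}\ \ge\ N^{1/200}.$$

For every fixed $k$, the minimum length of $\vartheta_r$ is therefore $2^{\Theta(r)}$. This proves Conjecture 1.1 of [NP]. Moreover, length $\mathrm{poly}(r)$ would require index $\Omega(r/\log^2r)$.

The next theorem depends only on which coefficients are nonzero.

**Theorem 2 (sifted sets).** *Let $q_1,\dots,q_m$ be pairwise coprime, with product $W$. For each $j$, let $S_j\subset\mathbb Z/q_j$ be nonempty and not a coset of a subgroup. Suppose (1) has index at most $k$, and that for some finite interval $I$ the image of $\{n\in I:F(n)\neq0\}$ in $\mathbb Z/W$ is exactly $S_1\times\dots\times S_m$. Then*

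$$M\cdot\bigl(k+\log (2BW)\bigr)^{Ck\log 2k}\ \ge\ 2^{m/16000}.$$

**Corollary 3 (operations).** *Consider any of the following operations:*

- *the union of $m$ short GFs;*
- *the intersection of $m$ short GFs;*
- *the projection of one bivariate short GF;*
- *the Minkowski sum of two short GFs.*

*There are inputs with finite support, index $1$ and total length $O(m^2\log m)$ whose output requires size $2^{\Omega_k(m)}$ at every fixed index $k$.*

**Corollary 4 (primes and supports).** *Fix $k$. Suppose (1) has index at most $k$, and $\{0\le n\le N:F(n)\ne0\}$ is the set of primes, or the set of squares, in $[0,N]$. Then (1) has size*

$$2^{\Omega_k(\log N/\log\log N)}.$$

*The same bound holds for the length of any finitely supported multivariate short GF of index at most $k$ whose projection is one of these sets.*

In particular, the primes conjecture of [NP] holds. Let $\mathsf G$ be their class of languages with short GFs of polynomial length and bounded index, and $\Sigma_1^{\mathsf G}$ the class of projections of such GFs. We also obtain

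$$\mathsf G\subsetneq\Sigma_1^{\mathsf G}\subsetneq\mathsf{P/poly}.\tag{2}$$

The proofs go through the *spiky rank* of Hambardzumyan et al. [H+]. A complex matrix is *spiky* if it equals $\sum_j u_jv_j^{\mathsf T}$, where the $u_j$ have pairwise disjoint supports and so do the $v_j$. The spiky rank $\operatorname{spr}(A)$ is the least number of spiky matrices with sum $A$. Our main new tool is a bound of the kind left open in [T, Y].

**Theorem 5 (zero pattern of disjointness).** *Let $A$ be a complex matrix with rows and columns indexed by the subsets of $\{1,\dots,m\}$. If $A(x,y)\ne0$ exactly when $x\cap y=\varnothing$, then*

$$\operatorname{spr}(A)\ge\tfrac14\,2^{m/16000}.$$

The matrix of an exact threshold gate is spiky. So Theorem 5 also shows that depth-two circuits of exact threshold gates need $2^{\Omega(m)}$ gates to compute $\bigvee_i(x_i\wedge y_i)$.

### What is cited

We use Brion's theorem, Barvinok's cone decomposition, Linnik's theorem, and the theorem of [O1] stated as Theorem E in §3. The last is a November 2026 preprint result. I quote it in the form given in [LZ, Theorem A] and do not reprove it. All the lower bounds above depend on it. No complexity-theoretic conjecture is used, and the constants have not been optimized.

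## 2. Lattice point counts have small spiky rank

Spiky rank is subadditive and is at most the rank. It does not increase when rows or columns are deleted or rescaled. The entrywise product of two spiky matrices is spiky, so spiky rank is submultiplicative under entrywise products.

A *comparison matrix* has entries $\mathbf 1[f(x)\le g(y)]$, or entries $\mathbf 1[f(x)<g(y)]$, for real functions $f,g$. If it has at most $2^\lambda$ rows, its spiky rank is at most $\lambda+1$. This is standard (compare [HP]). Relabel the values so that the condition reads $i(x)<j(y)$ for integers in $[0,2^\lambda]$. Then split according to the most significant bit at which $i(x)$ and $j(y)$ differ. Each part is spiky, with one block for each common prefix.

For $w\in(\mathbb C^\times)^d$ and $z\in\mathbb Z^d$, write $w^z=\prod_i w_i^{z_i}$.

**Lemma 6.** *Let $d\ge1$, $e\le d+5$ and $\lambda\ge\max(d,2)$. Let $G\in\mathbb Z^{e\times d}$ have entries of absolute value at most $2^\lambda$, and suppose $\{z\in\mathbb R^d:Gz\le0\}=\{0\}$. Let $\alpha:\mathcal X\to\mathbb Z^e$ and $\beta:\mathcal Y\to\mathbb Z^e$ be arbitrary maps on finite sets, with $|\mathcal X|\le2^\lambda$. For every $w\in(\mathbb C^\times)^d$, the matrix*

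$$A(x,y)=\sum_{z\in\mathbb Z^d:\ Gz\le\alpha(x)+\beta(y)}w^z$$

*has spiky rank at most $\lambda^{O(d\log 2d)}$, with an absolute implied constant.*

*Proof.* Steps 1–3 follow the parametric form of Barvinok's method [BP, VW].

*Step 1: make the polytopes simple.* Each minimal dependent set of rows of $G$ supports a nonzero integer vector $\nu$ with $\nu^{\mathsf T}G=0$. Choose a rational $\eta\in(0,1)^e$ such that $\nu\cdot\eta\notin\mathbb Z$ for each of these finitely many vectors. For $\theta\in\mathbb Z^e$ put

$$P_\theta=\{z\in\mathbb R^d:Gz\le\theta+\eta\}.$$

This has the same integer points as $\{Gz\le\theta\}$. The rows that are tight at any point are linearly independent, so $P_\theta$ is empty or a simple polytope.

For a set $I$ of $d$ independent rows, put $v_I(\theta)=G_I^{-1}(\theta+\eta)_I$ and $K_I=\{z:G_Iz\le0\}$. The vertices of $P_\theta$ correspond bijectively to the sets $I$ with $v_I(\theta)\in P_\theta$. The tangent cone at such a vertex is $v_I(\theta)+K_I$.

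*Step 2: decompose the cones.* Barvinok's decomposition [B94, BP] writes a simplicial cone of determinant $\Delta>1$, modulo lower-dimensional cones, as a signed sum of at most $d$ simplicial cones of determinant at most $\Delta^{(d-1)/d}$.

Apply it to the polar of $K_I$, whose determinant is at most $d!\,2^{\lambda d}\le2^{2\lambda^2}$. After $O(d\log\lambda)$ rounds, all cones are unimodular. Taking polars again writes $K_I$ as a signed sum of $\lambda^{O(d\log2d)}$ unimodular cones $K$, modulo cones containing lines. Cones containing lines have rational generating function zero.

Brion's theorem (see [BP]) says that the generating function of a rational polytope is the sum of those of its vertex tangent cones. Therefore

$$
\sum_{z\in P_\theta\cap\mathbb Z^d}\mathbf t^z
=\sum_{I,K}\pm\,\mathbf 1[v_I(\theta)\in P_\theta]\,
\frac{\mathbf t^{\gamma}}{\prod_{j=1}^d(1-\mathbf t^{u_j})},
\qquad
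\gamma=\sum_{j=1}^d\bigl\lceil u_j^*\cdot v_I(\theta)\bigr\rceil u_j .
$$

Here $u_1,\dots,u_d$ is the lattice basis generating $K$, and $u_1^*,\dots,u_d^*$ is the dual basis. The list of pairs $(I,K)$ does not depend on $\theta$.

*Step 3: specialize.* Choose $\xi\in\mathbb R^d$ orthogonal to none of the $u_j$. Substitute $t_i=w_i\exp(\tau\xi_i)$ and take the constant term at $\tau=0$. Each denominator vanishes to order at most $d$. So the pair $(I,K)$ contributes

$$\mathbf 1[v_I(\theta)\in P_\theta]\;w^\gamma\,\pi(\xi\cdot\gamma),\tag{3}$$

where $\pi$ is a polynomial of degree at most $d$ that does not depend on $\theta$.

*Step 4: separate $x$ from $y$.* Put $\theta=\alpha(x)+\beta(y)$. The indicator in (3) is a product of $e-d$ comparisons. We also have $u_j^*\cdot v_I(\theta)=f_j(x)+g_j(y)$ for some real functions $f_j,g_j$, and

$$
\lceil f_j+g_j\rceil=\lceil f_j\rceil+\lceil g_j\rceil-\kappa_j,\qquad
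\kappa_j=\mathbf 1\bigl[(\lceil f_j\rceil-f_j)+(\lceil g_j\rceil-g_j)\ge1\bigr].
$$

Split (3) according to the value of $\kappa\in\{0,1\}^d$. The indicator of each value is a product of $d$ comparisons. For fixed $\kappa$, the vector $\gamma$ has the form $\gamma'(x)+\gamma''(y)$, and so $w^\gamma\pi(\xi\cdot\gamma)$ has rank at most $d+1$.

Thus (3) has spiky rank at most $2^d(d+1)(\lambda+1)^e$. Summing over the at most $2^e\lambda^{O(d\log2d)}$ pairs $(I,K)$ proves the lemma. ∎

## 3. Planar prices of tensors

A *tensor on a finite set $J$ of sites* is an element of $\bigotimes_{\mathsf X\in J}V_{\mathsf X}$, where the $V_{\mathsf X}$ are finite-dimensional complex vector spaces. We write $|i\rangle_{\mathsf X}$ for basis vectors at $\mathsf X$. A tensor on a subset of $J$ is regarded as a tensor on $J$ by putting $\mathbb C$ at the other sites.

A *restriction* of a tensor is obtained by applying a linear map at each site. Direct sums and tensor products are formed site by site. A *spectral point* on $J$ is a nonnegative function $\varphi$ on tensors that does not increase under restriction and satisfies

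$$\varphi(S\oplus T)=\varphi(S)+\varphi(T),\qquad \varphi(S\otimes T)=\varphi(S)\varphi(T),\qquad\varphi(0)=0,\qquad\varphi(1)=1.$$

For $|I|\ge2$ put

$$\langle n\rangle_I=\sum_{i=0}^{n-1}\ \bigotimes_{\mathsf X\in I}|i\rangle_{\mathsf X}.$$

When $|I|=2$, this is a *wire* of dimension $n$.

Our sites are points of $\mathbb R^2$. Let $h(I)$ be half the perimeter of the convex hull of $I$. For collinear $I$, this is the length of the hull.

**Theorem E** ([O1, Theorem 1.1(1),(2)]; see [LZ, Theorem A]). *There are spectral points $\varphi_J$, one for each finite noncollinear $J\subset\mathbb R^2$, with the following properties.*

1. *For distinct $\mathsf X,\mathsf Y\in J$, we have $\varphi_J(\langle2\rangle_{\{\mathsf X,\mathsf Y\}})^{h(J)}=2^{|\mathsf{XY}|}$, where $|\mathsf{XY}|$ is the Euclidean distance.*
2. *For noncollinear $I\subset J$ and every tensor $T$ on $I$, we have $\varphi_I(T)^{h(I)}=\varphi_J(T)^{h(J)}$.*

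Define the *price* of $T$ by $\Phi(T)=\varphi_J(T)^{h(J)}$, where $J$ is any finite noncollinear set containing the sites of $T$. By property 2, the choice of $J$ does not matter. The price is multiplicative and does not increase under restriction. We need four further facts.

**(P1)** For tensors on a noncollinear set $J$, the function $\Phi^{1/h(J)}$ is additive on direct sums and subadditive on ordinary sums. Indeed, an ordinary sum is a restriction of the direct sum.

**(P2)** $\Phi(\langle n\rangle_I)=n^{h(I)}$.

For noncollinear $I$ this is additivity. For a wire it follows from property 1 by comparing powers of $n$ with powers of $2$. For other collinear $I$, restrict to the wire between the endpoints to get the lower bound. For the upper bound, note that $\langle n\rangle_I$ is a restriction of $\langle n\rangle_{I\cup\{\mathsf Z\}}$, and let $\mathsf Z$ approach the segment from off its line.

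**(P3)** Moving an $n$-dimensional tensor factor from site $\mathsf X$ to site $\mathsf Y$ multiplies the price by at most $n^{|\mathsf{XY}|}$. To move it, tensor with a wire and contract at $\mathsf X$.

**(P4)** Suppose $T_0+\tau T_1+\dots+\tau^DT_D$ is a restriction of $T$ for every $\tau\ne0$. Then $\Phi(T_0)\le\Phi(T)$.

This is the usual interpolation argument. The tensor $T_0^{\otimes j}$ is a linear combination of $jD+1$ restrictions of $T^{\otimes j}$. Apply (P1), take $j$-th roots and let $j\to\infty$.

## 4. Proof of Theorem 5

We attach a tensor to the matrix and estimate its price in two ways. The upper estimate, and the idea of isolating a term of dominant price, follow [LZ]. The new step is the lower estimate. Two sites guess which coordinates a third site is reading. Correct guesses cancel the unknown matrix entries, while incorrect guesses have small price whatever those entries are.

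The theorem is trivial for $m<1152$. Otherwise put

$$n=\lfloor m/1152\rfloor,\qquad q=2^{288},\qquad Q=q^n,$$

and let $[q]$ denote the set of bit strings of length $288$.

**Step 1: a submatrix.** By the Gilbert–Varshamov bound, there is a code $\mathcal C\subset\{0,1\}^n$ with pairwise Hamming distances at least $n/4$ and size $L\ge2^{n/6}$.

Write $x\in[q]^{2n}$ as $(x_{j,0},x_{j,1})_{j\le n}$. For $c\in\{0,1\}^n$, put $x_c=(x_{j,c_j})_{j\le n}$, and let $\bar c$ be the bitwise complement of $c$.

Label $1152n$ elements of the ground set by quadruples $(j,i,l,\epsilon)$, with $1\le j\le n$, $1\le l\le288$ and $i,\epsilon\in\{0,1\}$.

- To $x\in[q]^{2n}$ assign the set of quadruples in which $\epsilon$ is the $l$-th bit of $x_{j,i}$.
- To $(c,y)\in\mathcal C\times[q]^n$ assign the set of quadruples in which $i=c_j$ and $\epsilon$ differs from the $l$-th bit of $y_j$.

These two sets are disjoint exactly when $y=x_c$. So $A$ has a $Q^2\times LQ$ submatrix $A'$ whose entry in row $x$ and column $(c,y)$ is nonzero exactly when $y=x_c$. Call that nonzero entry $w(x,c)$, and let $s=\operatorname{spr}(A')$.

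**Step 2: the sites.** Take

$$\mathsf A'=(-9,0),\quad \mathsf A=(-5,0),\quad \mathsf O=(0,0),\quad \mathsf B=(5,0),\quad \mathsf B'=(9,0),\quad \mathsf C=(0,12).$$

Then $|\mathsf{AC}|=|\mathsf{BC}|=13$ and $|\mathsf A'\mathsf C|=|\mathsf B'\mathsf C|=15$. With $J=\{\mathsf A,\mathsf A',\mathsf B,\mathsf B',\mathsf C\}$, we have

$$h(\{\mathsf A,\mathsf B,\mathsf C\})=18,\qquad h(J)=24.$$

Define

$$T=\sum_{x,c,y}A'\bigl(x,(c,y)\bigr)\,|x\rangle_{\mathsf A}|x\rangle_{\mathsf B}|c,y\rangle_{\mathsf C}
=\sum_{x,c}w(x,c)\,|x\rangle_{\mathsf A}|x\rangle_{\mathsf B}|c,x_c\rangle_{\mathsf C}.$$

**Step 3: the upper estimate.** The tensor $T$ depends linearly on $A'$. Consider a spiky matrix $\sum_j u_jv_j^{\mathsf T}$ of the same format, with all $u_j,v_j$ nonzero. Its tensor is

$$\sum_j\Bigl(\sum_xu_j(x)\,|x\rangle_{\mathsf A}|x\rangle_{\mathsf B}\Bigr)\otimes v_j .$$

This is a restriction of a direct sum of at most $LQ$ wires between $\mathsf A$ and $\mathsf B$. Their dimensions $K_j=|\operatorname{supp}u_j|$ satisfy $\sum_j K_j\le Q^2$. By (P1), (P2) and Hölder's inequality, the value of $\Phi^{1/18}$ on this tensor is at most

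$$\sum_jK_j^{10/18}\le (LQ)^{8/18}(Q^2)^{10/18}.$$

Summing over the $s$ spiky matrices gives

$$\Phi(T)\le s^{18}L^8Q^{28}.\tag{4}$$

**Step 4: guessing.** At $\mathsf A$ and at $\mathsf B$, respectively, apply the linear maps

$$
|x\rangle\mapsto\sum_{a\in\mathcal C}|a,x_a\rangle\otimes|a,x_{\bar a}\rangle,
\qquad
|x\rangle\mapsto\sum_{b\in\mathcal C}\frac1{w(x,b)}\,|b,x_b\rangle\otimes|b,x_{\bar b}\rangle .
$$

Move the two second factors to $\mathsf A'$ and $\mathsf B'$. Each has dimension $LQ$ and travels distance $4$. The resulting tensor on $J$ is $S=\sum_{a,b,c\in\mathcal C}S_{abc}$, where

$$
S_{abc}=\sum_x\frac{w(x,c)}{w(x,b)}\,
|a,x_a\rangle_{\mathsf A}\,|a,x_{\bar a}\rangle_{\mathsf A'}\,
|b,x_b\rangle_{\mathsf B}\,|b,x_{\bar b}\rangle_{\mathsf B'}\,
|c,x_c\rangle_{\mathsf C}.
$$

By (P3) and (4),

$$\Phi(S)\le(LQ)^8\,\Phi(T)\le s^{18}L^{16}Q^{36}.\tag{5}$$

**Step 5: correct guesses.** In $S_{ccc}$ the weights cancel. Up to relabeling basis vectors, it is

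$$\langle Q\rangle_{\{\mathsf A,\mathsf B,\mathsf C\}}\otimes\langle Q\rangle_{\{\mathsf A',\mathsf B'\}},$$

which has price $Q^{18}\cdot Q^{18}$. All five sites carry the label $c$, so $S_0=\sum_cS_{ccc}$ is a direct sum on $J$. Hence

$$\Phi(S_0)^{1/24}=LQ^{3/2}.\tag{6}$$

**Step 6: incorrect guesses.** Fix $a,b,c$, not all equal. Let $I_{j,i}$ be the set of sites at which the coordinate $x_{j,i}$ appears in $S_{abc}$. It consists of one of $\mathsf A,\mathsf A'$, one of $\mathsf B,\mathsf B'$, and also $\mathsf C$ if $i=c_j$. In particular, its convex hull contains $\mathsf O$.

The tensor $S_{abc}$ is a restriction of

$$\bigotimes_{j,i}\ \langle q\rangle_{I_{j,i}\cup\{\mathsf O\}}.$$

Indeed, in this product the site $\mathsf O$ holds all of $x$, so we can apply the functional $|x\rangle\mapsto w(x,c)/w(x,b)$ there. The other sites append their fixed labels. By (P2),

$$\log_q\Phi(S_{abc})\le\sum_{j,i}h(I_{j,i}).$$

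Put $\nu_j=\mathbf 1[a_j\ne c_j]+\mathbf 1[b_j\neq c_j]$.

- For $i=c_j$, the set $I_{j,i}$ is a triangle with $\nu_j$ primed vertices, so $h(I_{j,i})=18+3\nu_j$.
- For $i\ne c_j$, it is a pair with $2-\nu_j$ primed points, so $h(I_{j,i})=18-4\nu_j$.

The total is $36n-\sum_j\nu_j$. The distance of the code gives $\sum_j\nu_j\ge n/4$. Therefore

$$\Phi(S_{abc})^{1/24}\le Q^{3/2}q^{-n/96}=8^{-n}Q^{3/2}.\tag{7}$$

**Step 7: conclusion.** The tensor $S_0$ is $S$ minus the incorrect terms. There are fewer than $L^3\le4^nL$ of these. By (P1), (6) and (7),

$$\Phi(S)^{1/24}\ge(1-2^{-n})LQ^{3/2}\ge\tfrac12LQ^{3/2}.$$

Comparing with (5) gives $s^{18}\ge2^{-24}L^8$. Thus

$$\operatorname{spr}(A)\ge s\ge2^{-4/3+2n/27}\ge\tfrac14\,2^{m/16000}.\qquad∎$$

## 5. The Fourier matrix

Let $\omega=\exp(2\pi\mathrm i/n)$ and $\mathcal F=(\omega^{xy})_{0\le x,y<n}$.

**Proposition 7.** $\operatorname{spr}(\mathcal F)=\Omega(n^{1/50})$.

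This is not new: a better exponent follows from [T, Theorem A], which uses further results from OpenAI's preprints. We include a short proof so that Theorem E remains our only recent input. It uses a special case of the copying inequality of [O1], proved with the quadratic weights of [O2], and a weighted swap as in [T].

**Lemma 8.** *Let $T=\sum_{a=0}^{n-1}|a\rangle_{\mathsf X}|a\rangle_{\mathsf Y}\otimes T_a$, and let $\mathsf O$ be an interior point of the segment $\mathsf{XY}$. Then $T'=\sum_a|a\rangle_{\mathsf X}|a\rangle_{\mathsf Y}|a\rangle_{\mathsf O}\otimes T_a$ satisfies $\Phi(T')\le3^{|\mathsf{XY}|}\Phi(T)$.*

*Proof.* Tensor $T$ with $\langle3n\rangle_{\{\mathsf X,\mathsf Y,\mathsf O\}}$, which has price $(3n)^{|\mathsf{XY}|}$. Local Fourier transforms turn the new factor into

$$\sum_{i+j+l\equiv0\ (\mathrm{mod}\ 3n)}|i\rangle_{\mathsf X}|j\rangle_{\mathsf Y}|l\rangle_{\mathsf O}.$$

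By local maps, keep only the indices $i\equiv u-2a$, $j\equiv-v$ and $l\equiv2g$ with $0\le u,v,g<n$, and relabel them $u,v,g$. Since $|u-v+2(g-a)|<3n$, we obtain

$$\sum_{u-v=2(a-g)}|a,u\rangle_{\mathsf X}\,|a,v\rangle_{\mathsf Y}\,|g\rangle_{\mathsf O}\otimes T_a .$$

Scale the basis vectors at the three sites by $\tau^{au-a^2}$, $\tau^{-av}$ and $\tau^{g^2}$. The total exponent of each term is $(a-g)^2$. The constant term in $\tau$ is therefore $T'\otimes\langle n\rangle_{\{\mathsf X,\mathsf Y\}}$. Now (P4) gives $\Phi(T')\,n^{|\mathsf{XY}|}\le\Phi(T)\,(3n)^{|\mathsf{XY}|}$. ∎

*Proof of Proposition 7.* Take the sites $\mathsf A=(-1,1)$, $\mathsf B=(1,1)$, $\mathsf C=(1,-1)$, $\mathsf D=(-1,-1)$, and put

$$H=\sum_{a,b,c,d}\mathcal F_{ab}\mathcal F_{bc}\mathcal F_{cd}\mathcal F_{da}\,|a\rangle_{\mathsf A}|b\rangle_{\mathsf B}|c\rangle_{\mathsf C}|d\rangle_{\mathsf D}.$$

The coefficient is $\omega^{(a+c)(b+d)}$. Inverse Fourier transforms at the four sites turn $H$ into a nonzero multiple of

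$$\sum_{x,y}\omega^{-xy}\,|x\rangle_{\mathsf A}|y\rangle_{\mathsf B}|x\rangle_{\mathsf C}|y\rangle_{\mathsf D}.$$

Use Lemma 8 twice to copy $x$ and $y$ to the origin, and apply the functional $|x,y\rangle\mapsto\omega^{xy}$ there. What remains is one wire of dimension $n$ on each diagonal. Hence

$$\Phi(H)\ge(n/3)^{4\sqrt2}.\tag{8}$$

Now write $\mathcal F$ as a sum of $s$ spiky matrices. Let $R$ be the sum of their blocks with more than $n^{1/3}$ rows, and put $S=\mathcal F-R$. Then $R$ has rank at most $sn^{2/3}$, and $S$ has at most $sn^{4/3}$ nonzero entries. The identity

$$\mathcal F_{ab}\mathcal F_{cd}=R_{ab}R_{cd}+S_{ab}\mathcal F_{cd}+R_{ab}S_{cd}$$

splits $H$ into three tensors. Put $\rho=s^2n^{4/3}$.

- The first, viewed as a matrix with rows $(a,d)$ and columns $(b,c)$, has rank at most $(\operatorname{rank}R)^2\le\rho$.
- The other two, viewed as matrices with rows $(a,b)$ and columns $(c,d)$, have at most $\rho$ nonzero rows or at most $\rho$ nonzero columns. So they also have rank at most $\rho$.

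The first tensor can thus be built from a wire of dimension at most $\rho$ between $(-0.1,0)$ and $(0.1,0)$. Apply linear maps at its ends, and then move four $n$-dimensional factors to the corners, each over distance $\sqrt{1.81}$. The other two tensors are built in the same way from a vertical wire. By (P1)–(P3),

$$\Phi(H)\le3^4\,\rho^{0.2}\,n^{4\sqrt{1.81}}\le81\,s^{0.4}\,n^{5.6482}.$$

Since $4\sqrt2>5.6568$, comparison with (8) gives $s^{0.4}=\Omega(n^{0.0086})$, and so $s=\Omega(n^{1/50})$. ∎

## 6. Proofs of the main results

The identity

$$\frac1{1-wt^{-b}}=\frac{-w^{-1}t^b}{1-w^{-1}t^b}$$

lets us assume that all $b_{ij}>0$, without changing $M$, $B$ or the index. Writing $b_i=(b_{ij})_j$ and $w_i=(w_{ij})_j$, we then have

$$F(v)=\sum_{i=1}^Mc_i\sum_{\substack{u\in\mathbb Z_{\ge0}^{k_i}\\ a_i+b_i\cdot u=v}}w_i^{\,u}.\tag{9}$$

When applying Lemma 6, we count each equation as two inequalities.

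### Proof of Theorem 1

We may assume $N\ge16$. Put $n=\lfloor\sqrt N/4\rfloor$ and $\zeta=\exp(\pi\mathrm i/n)$. For $0\le x,y<n$, let $z=n+x+y$ and define

$$A(x,y)=\sum_{v=n^2}^{9n^2}\zeta^{v}\,F(v)\,F(v+2z+1).$$

All arguments of $F$ lie in $[0,N]$.

We use the classical device of recognizing $z^2$ from the gap to the next square. A nonzero term has $v=a^2$ and $v+2z+1=(a+\delta)^2$, with $a\ge n$ and $\delta\ge1$. Then $\delta(2a+\delta)=2z+1$, so $\delta$ is odd. Since $2z+1<6n$, we cannot have $\delta\ge3$. Thus $\delta=1$ and $a=z$. This term does occur, because $n\le z<3n$. Hence

$$A(x,y)=\zeta^{z^2}=\zeta^{(n+x)^2}\,\zeta^{y^2+2ny}\,\omega^{xy}.$$

So $A$ is the Fourier matrix with its rows and columns rescaled by nonzero factors. Proposition 7 gives $\operatorname{spr}(A)=\Omega(N^{1/100})$.

Now substitute (9) for both occurrences of $F$. This writes $A$ as a linear combination of $M^2$ matrices, indexed by pairs $(i,i')$. Each is the sum of $\zeta^vw_i^uw_{i'}^{u'}$ over the integer points $(v,u,u')$ satisfying

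$$u,u'\ge0,\qquad n^2\le v\le9n^2,\qquad b_i\cdot u-v=-a_i,\qquad b_{i'}\cdot u'-v=2(n+x+y)+1-a_{i'}.$$

This system has $d\le2k+1$ variables and $d+5$ inequalities. Its recession cone is $\{0\}$, and its right-hand side has the form $\alpha(x)+\beta(y)$. Lemma 6 applies with $\lambda=3(k+\log(2BN))$ and gives

$$M^2\,\lambda^{O(k\log2k)}\ge\operatorname{spr}(A)=\Omega(N^{1/100}).$$

Take square roots. Since $k+\log(2BN)\ge2$, all constant factors can be absorbed into $C$. ∎

### Proof of Theorem 2

A nonempty subset of a finite abelian group that is closed under $(\sigma,\sigma',\sigma'')\mapsto\sigma'+\sigma''-\sigma$ is a coset of a subgroup. So for each $j$ there are $\sigma_j,\sigma_j',\sigma_j''\in S_j$ with $\sigma_j'+\sigma_j''-\sigma_j\notin S_j$.

For subsets $x,y\subset\{1,\dots,m\}$, use the Chinese remainder theorem to choose integers $\alpha(x),\beta(y)$ such that, for every $j$,

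$$
\alpha(x)\equiv\begin{cases}\sigma_j,&j\notin x,\\ \sigma_j',&j\in x,\end{cases}
\qquad
\beta(y)\equiv\begin{cases}0,&j\notin y,\\ \sigma_j''-\sigma_j,&j\in y,\end{cases}
\pmod{q_j}.
$$

Then $\alpha(x)+\beta(y)$ lies in $S_1\times\dots\times S_m$ modulo $W$ exactly when $x\cap y=\varnothing$. Define

$$A(x,y)=\sum_{\substack{v\in I\\ v\equiv\alpha(x)+\beta(y)\ (\mathrm{mod}\ W)}}F(v)\,\zeta^v .$$

By hypothesis, this is a nonzero Laurent polynomial in $\zeta$ exactly when $x\cap y=\varnothing$. Choose $\zeta\in\mathbb C^\times$ that is a root of none of these finitely many nonzero polynomials. Theorem 5 then gives $\operatorname{spr}(A)\ge\frac14 2^{m/16000}$.

By (9), the matrix $A$ is a linear combination of $M$ matrices. The $i$-th is the sum of $\zeta^vw_i^u$ over the integer points $(v,u,l)$ satisfying

$$u\ge0,\qquad v\in I,\qquad b_i\cdot u-v=-a_i,\qquad v-Wl=\alpha(x)+\beta(y).$$

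This system has $d\le k+2$ variables, $d+4$ inequalities and recession cone $\{0\}$. The matrix has $2^m\le W$ rows. Lemma 6, with $\lambda=3(k+\log(2BW))$, gives $\operatorname{spr}(A)\le M\lambda^{O(k\log2k)}$. Absorbing constants into $C$ finishes the proof. ∎

For the rest of the paper, $p_1,\dots,p_m$ are the first $m$ odd primes and $W$ is their product. Then $\log W=O(m\log m)$. For these moduli and fixed $k$, the conclusion of Theorem 2 implies size $2^{\Omega_k(m)}$. A subset $S_j\subset\mathbb Z/p_j$ with $1<|S_j|<p_j$ is never a coset.

### Proof of Corollary 3

Let $U_j$ be the set of multiples of $p_j$ in $[0,W)$. Its GF is $(1-t^W)/(1-t^{p_j})$. Both $U_j$ and its complement in $[0,W)$ have GFs of index $1$ and length $O(m\log m)$. Put $U=\bigcup_jU_j$. In each case below we apply Theorem 2 with $S_j=(\mathbb Z/p_j)\setminus\{0\}$. The last two constructions follow [NP].

*Intersection.* The intersection of the complements of the $U_j$ is the set of integers in $[0,W)$ coprime to $W$. Theorem 2 applies directly.

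*Union.* If $f$ is the GF of $U$, apply Theorem 2 to $1/(1-t)-f$ on the interval $[0,W)$.

*Projection.* The bivariate GF

$$\sum_{j=1}^m u^j\,\frac{1-t^W}{1-t^{p_j}}$$

has index $1$ and length $O(m^2\log m)$. Its projection is $U$.

*Minkowski sum.* Let $X=\bigcup_{j=1}^m(U_j+jW)$ and $Y=\{0,W,\dots,(m-1)W\}$. The union defining $X$ is disjoint, so both sets have GFs of index $1$ and length $O(m^2\log m)$. Moreover,

$$(X+Y)\cap[mW,(m+1)W)=U+mW .$$

If $f$ is the GF of $X+Y$, apply Theorem 2 to $1/(1-t)-f$ on this interval. ∎

Inclusion–exclusion gives representations of index $1$ and length $2^{O(m)}$ for all four outputs. So for these examples, the exponent in Corollary 3 has the right order.

### Proof of Corollary 4

Linnik's theorem [L] gives an absolute constant $L_0\ge2$ such that, for every $W\ge2$, each reduced residue class modulo $W$ contains a prime at most $W^{L_0}$. Choose the largest $m$ with $(p_1\cdots p_m)^{L_0}\le N$. Then $m=\Omega(\log N/\log\log N)$.

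*Primes.* Subtract the $m$ monomials $F(p_j)t^{p_j}$ from $f$, which increases the size by at most $m$. The remaining support in $[0,N]$ maps exactly onto the reduced classes modulo $W$. Apply Theorem 2 with $S_j=(\mathbb Z/p_j)\setminus\{0\}$.

*Squares.* Since $W^2\le N$, the support in $[0,N]$ maps exactly onto $S_1\times\dots\times S_m$, where $S_j$ is the set of the $(p_j+1)/2$ squares modulo $p_j$. Theorem 2 applies again.

*Projections.* Let $g(t,\mathbf u)$ be a finitely supported multivariate short GF. Substitute generic nonzero complex numbers for the variables $\mathbf u$. No denominator vanishes identically, and no nonzero coefficient of a power of $t$ becomes zero. The result has the form (1), with index at most $k$ and size at most the length of $g$. Its support is the projection of the support of $g$, so the bounds just proved apply. ∎

### Proof of (2)

The inclusions are proved in [NP]. The language of squares lies in $\mathsf P$, and by Corollary 4 it is not in $\Sigma_1^{\mathsf G}$. So the second inclusion is strict.

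For the first, consider the language whose strings of length $r$ encode the integers in $[0,2^r)$ divisible by one of $p_1,\dots,p_m$, where $m=\lfloor\sqrt r\rfloor$. It lies in $\Sigma_1^{\mathsf G}$, by the projection construction in Corollary 3 with the progressions truncated at $2^r$. For large $r$ we have $W\le2^r$, so the argument for unions shows that its GF needs size $2^{\Omega_k(\sqrt r)}$ at index $k$. Hence it is not in $\mathsf G$. ∎
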